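\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathfrak B}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
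\newtheorem{ex}[theorem]{Examples}

\title{The free energy of non-convex matrix models at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study multi-matrix models whose potential has finitely many non-degenerate minima, each of which may be an irreducible tuple of non-commuting matrices. At every fixed and sufficiently low temperature we prove that the free energy has a limit, and we expand the partition function and the expected traces of polynomials to all orders in the dimension. The expansion contains a theta function, as in the multi-cut regime of one matrix. We also exhibit a confining polynomial model in which a moment has one limit in even dimension and another in odd dimension. The proofs rest on a convex minorant of the action on the Voronoi cells of its set of minima.
\end{abstract}

\section{Introduction}

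Since the work of 't~Hooft \cite{tH} and of Br\'ezin, Itzykson, Parisi and Zuber \cite{BIPZ}, integrals over several large Hermitian matrices have been used to count maps and to model gauge theories. Given a self-adjoint polynomial $\mathcal U$ in $d$ non-commuting variables, set
\begin{equation}\label{model}
Z_N=\Big(\frac N{2\pi}\Big)^{dN^2/2}\int_{\M_N(\C)_{sa}^d}e^{-N\Tr\mathcal U(X)}\,dX,
\end{equation}
and let $\mu_N$ be the probability measure with density proportional to the integrand. One wants to know whether the free energy $N^{-2}\log Z_N$ converges, whether the normalized traces $\tr P(X)$ converge under $\mu_N$, and what the corrections are.

For $d=1$ both limits exist \cite{BAG}. When the eigenvalues occupy several wells of the potential, the corrections oscillate with $N$ and are described by a theta function. This was predicted in \cite{BDE,Ey} and proved in \cite{Sh,BoG}; see \cite{BGK} for mean-field interactions. These proofs start from the joint density of the eigenvalues.

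For $d\ge2$ there is in general no such density, and most results concern a single well. Near the quadratic potential, Guionnet and Maurel-Segala \cite{GM1} obtained the limit and Maurel-Segala \cite{Ma} the higher orders. Parraud and Schnelli \cite{PS} proved the expansion in $N^{-2}$ on a range of couplings that does not depend on the order. Convex potentials are treated in \cite{GS,Je,JNP}, and interactions that reduce to spherical integrals in \cite{Gu}. The closest work to ours is \cite{GM2}, where Guionnet and Maurel-Segala began the study of $\mathcal U=\beta V+W$ for large $\beta$. They proved tightness for a large class of potentials, which they call trapping. They proved convergence at fixed $\beta$ when $V$ is strictly convex and, under further conditions, when $V=\sum_iV_i(X_i)$ contains no interaction. For a commutator interaction they described the iterated limit $N\to\infty$, $\beta\to\infty$. The non-convex problem has otherwise remained largely open, see \cite[Section 1]{JNP}. One obstacle is that the Schwinger--Dyson equations have many solutions.

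We solve the low temperature problem under the matrix analogue of the hypothesis of Laplace's method. Let $\rho_a\in\M_{n_a}(\C)^d_{sa}$, $1\le a\le r$, be irreducible and pairwise unitarily inequivalent tuples, which we call \emph{wells}. Put
\[
\I_N=\Big\{k\in\mathbb Z_{\ge0}^r:\sum_an_ak_a=N\Big\},\qquad
\Sigma=\Big\{\eps\in\R_{\ge0}^r:\sum_an_a\eps_a=1\Big\},\qquad
Y_k=\bigoplus_a\rho_a\otimes I_{k_a}.
\]
Let $O_k$ be the unitary orbit of $Y_k$, and $\Y_N=\bigcup_{k\in\I_N}O_k$. For large $N$ the set $\I_N$ is non-empty exactly when $N$ is a multiple of $n_0=\gcd(n_1,\dots,n_r)$. We write $\norm X_m^m=\sum_i\Tr|X_i|^m$ and measure distances with $\norm\cdot_2$.

\begin{defi}\label{morse}
A self-adjoint polynomial $V$ of degree $2p$ is a \emph{Morse potential} with wells $\rho_1,\dots,\rho_r$ if $\Tr V(\rho_a)=0$ for all $a$, and if there is $c>0$ such that for all $N$ and $X\in\M_N(\C)^d_{sa}$:
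\begin{itemize}
\item[(i)] the homogeneous part $V_{2p}$ of top degree satisfies $\Tr V_{2p}(X)\ge c\norm X_{2p}^{2p}$;
\item[(ii)] $\Tr V(X)\ge c\dist(X,\Y_N)^2$, provided that $\Y_N\neq\emptyset$.
\end{itemize}
\end{defi}

Nothing is assumed about the other critical points. Subsection \ref{sub:ass} gives an algebraic criterion for (ii). It covers commutator models with multi-well potentials and the $ABAB$ model with negative mass. It also shows that every finite family of wells occurs, and that every potential whose infimum is attained in some finite dimension has arbitrarily small Morse perturbations.

Almost every $X$ has a unique nearest point in $\Y_N$, and we denote by $k(X)$ the index of its orbit. Let $|W|$ be the sum of the moduli of the coefficients of $W$, and let
\[
\omega(0)=1,\qquad \omega(m)=(2\pi)^{-m/2}\,m^{-m^2/2}\,e^{3m^2/4}\prod_{j=0}^{m-1}j!\quad(m\geq1).
\]

\begin{theorem}\label{main}
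For every Morse potential $V$ there are $c_0,\beta_0>0$ with the following property. Let $\mathcal U=\beta V+W$, where $\beta\ge\beta_0$ and $W$ is self-adjoint, of degree at most $2p$, with $|W|\le c_0\beta$. Then there are analytic functions $f_g$ and $\alpha_g(\cdot,P)$ on $\Sigma$ such that, for every $h\ge0$ and every polynomial $P$, uniformly in $k\in\I_N$,
\begin{align}
Z_N\,\mu_N\big(k(X)=k\big)&=\frac{\omega(k_1)\cdots\omega(k_r)}{\omega(N)}\exp\Big(N^2F_0\big(\tfrac kN\big)+\sum_{g=1}^hN^{2-2g}f_g\big(\tfrac kN\big)+O(N^{-2h})\Big),\label{exp1}\\
\mu_N\big[\tr P(X)\,\big|\,k(X)=k\big]&=\sum_{g=0}^hN^{-2g}\alpha_g\big(\tfrac kN,P\big)+O(N^{-2h-2}).\label{exp2}
\end{align}
Here, with the constants $m_{ab}$ of \eqref{mab},
\begin{equation}\label{F0}
F_0(\eps)=\frac34-\frac{d-1}2\log\beta+\sum_a\Big(\frac{\eps_a^2}2\Big(\log\frac{\eps_a}{\beta n_a}-\frac32\Big)-\eps_a\Tr W(\rho_a)\Big)-\frac12\sum_{a,b}m_{ab}\eps_a\eps_b+f_0(\eps).
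\end{equation}
The function $F_0$ is strictly concave on $\Sigma$. If $\eps^*$ is its maximizer, then along all the integers
\[
\lim_{N\to\infty}N^{-2}\log Z_N=F_0(\eps^*).
\]
Along the multiples of $n_0$, $\tr P(X)$ converges to $\tau(P):=\alpha_0(\eps^*,P)$ almost surely and in expectation.
\end{theorem}

The coefficients are given by the convergent series \eqref{coef}. As in \cite{PS}, the range of parameters does not depend on $h$. The formulas hold up to the boundary of $\Sigma$, hence across the transitions at which a well empties. Away from these transitions we can sum over $k$. With $B_{2g}$ the Bernoulli numbers, put
\[
F_1=f_1+(r-1)\zeta'(-1)-\frac1{12}\sum_a\log\eps_a,\qquad
F_g=f_g+\frac{B_{2g}}{2g(2g-2)}\Big(\sum_a\eps_a^{2-2g}-1\Big)\quad(g\ge2).
\]

\begin{theorem}\label{theta}
In Theorem \ref{main}, assume that all the $\eps_a^*$ are positive. This holds for any fixed $W$ once $\beta$ is large. Write $F_g^{(m)}(x)$ for the $m$-th derivative of $F_g$ at $\eps^*$ in the direction $x$, and define polynomials $p_j$ by the formal identity
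\[
\sum_{j\ge0}z^jp_j(x)=\exp\Big(\sum_{g,m\geq0,\ 2g+m>2}z^{2g+m-2}\,\frac{F_g^{(m)}(x)}{m!}\Big).
\]
Then for every $h$, along the multiples of $n_0$,
\[
Z_N=N^{-\frac{r-1}{12}}\,e^{N^2F_0(\eps^*)+F_1(\eps^*)}\Big(\sum_{j=0}^h\frac{\Theta_N(p_j)}{N^j}+O(N^{-h-1})\Big),
\]
where
\[
\Theta_N(f)=\sum_{k\in\mathbb Z^r,\ \sum n_ak_a=N}f(k-N\eps^*)\,e^{\frac12F_0^{(2)}(k-N\eps^*)}.
\]
The leading term $\Theta_N(1)$ is bounded above and below by positive constants.
\end{theorem}

The sizes $n_a$ have no counterpart for one matrix, and they can affect the leading order. We use them to show that the tightness proved in \cite{GM2} cannot be improved to convergence.

\begin{theorem}\label{parity}
There is a self-adjoint polynomial potential in finitely many variables, trapping in the sense of \cite{GM2}, for which $\tr X_1$ converges in probability to a constant along the even integers, and to a different constant along the odd integers.
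\end{theorem}

The free energy does converge in this example. Whether it converges for every confining potential at every temperature is a question that we do not settle.

We record two consequences of Theorem \ref{main}. First, as the temperature goes to zero, the wells are filled according to the Plancherel measure of $\bigoplus_a\M_{n_a}(\C)$, whatever their shapes.

\begin{cor}\label{planch}
Fix $W$ and $P$. As $\beta\to\infty$,
\[
n_a\eps_a^*=\frac{n_a^2}{\sum_bn_b^2}+O\Big(\frac1{\log\beta}\Big),\qquad
\tau(P)=\sum_a\frac{n_a^2}{\sum_bn_b^2}\tr P(\rho_a)+O\Big(\frac1{\log\beta}\Big).
\]
\end{cor}

Second, we compute Voiculescu's microstates free entropy $\chi_g$, taken relative to the Gaussian measure as in \cite{PS}.

\begin{cor}\label{entropy}
The law $\tau$ of Theorem \ref{main} satisfies $\chi_g(\tau)=F_0(\eps^*)+\tau(\beta V+W)-\frac12\sum_i\tau(X_i^2)$, whether $\chi_g$ is defined with a $\limsup$ or with a $\liminf$.
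\end{cor}

Our proof writes $X=Y+H$, with $Y$ the nearest minimum. The Jacobian of these coordinates is a Faddeev--Popov determinant, and at the formal level this is the gauge-fixed perturbation theory of Dijkgraaf, Gukov, Kazakov and Vafa \cite{DGKV}. The difficulty is to compare that perturbation theory with the actual integral. An estimate at speed $N^2$ only makes $H$ small in normalized Hilbert--Schmidt norm, whereas one needs it to be small in operator norm. The new ingredient is Proposition \ref{support}. It says that the action, although not convex, lies above a strongly convex function on the whole Voronoi cell of $Y$, with equality on an operator norm ball. The non-convex integral therefore equals a convex one up to a factor $1+O(e^{-N})$. We expand the latter by iterating a master equation, in the spirit of \cite{PS}. We use weights of Catalan type on products of traces, an idea that we take from \cite{Ch,CJ}.

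Section 2 fixes the notation. Section 3 contains the criterion for Morse potentials, the reduction to a convex model and the master equation. Theorems \ref{main} and \ref{theta} are proved in Section 4, the corollaries in Section 5, and Theorem \ref{parity} in Section 6.

\section{General definitions}

\subsection{Matrices and non-commutative derivatives}

Let $\A_d=\C\langle X_1,\dots,X_d\rangle$. On $\M_N(\C)^d$ we use the scalar product $\langle X,X'\rangle=\sum_i\Tr X_i^*X_i'$. It determines gradients and Lebesgue measure on every subspace of $\M_N(\C)^d_{sa}$. The largest operator norm of the $X_i$ is denoted by $\norm X$. For a monomial $q$ we set
\[
\partial_iq=\sum_{q=q'X_iq''}q'\otimes q'',\qquad \D_iq=\sum_{q=q'X_iq''}q''q',
\]
and we write $(a\otimes b)\#K=aKb$. The gradient of $\Tr V$ is $\D V$. The trace of the linear map $K\mapsto aKb$ on $\M_N(\C)$ is $\Tr a\Tr b$.

The letters $c,C$ denote positive constants that depend only on $V$, unless we say otherwise. Constants in estimates $O(\cdot)$ as $N\to\infty$ may depend on everything except $N$ and $k$.

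We use the concentration of strongly log-concave measures \cite{Le}. If $\nu\propto e^{-\Psi}$ is a probability measure on a Euclidean space and $\Psi-a\norm\cdot_2^2$ is convex, then every $1$-Lipschitz real function $f$ satisfies
\begin{equation}\label{conc}
\nu\big(|f-\nu[f]|>u\big)\le2e^{-au^2}.
\end{equation}

\subsection{The algebra generated by the wells}

Let $\B=\bigoplus_a\M_{n_a}(\C)$ and $y=\bigoplus_a\rho_a\in\B^d$. Since the wells are irreducible and inequivalent, $y$ generates $\B$. For each $k\in\I_N$ we represent $\B$ on $\C^N$ by $y\mapsto Y_k$. The finite-dimensional $C^*$-algebra $\B\otimes\B^{op}$ then acts on the Hilbert space $\M_N(\C)$ through $\#$, and matrices over this algebra act on tuples.

Let $T$ be such a matrix, of size at most $d\times d$, and let $T_{ab}$ be its action on tuples of $n_a\times n_b$ matrices. Its action in dimension $N$ is the direct sum, over $a$ and $b$, of $k_ak_b$ copies of $T_{ab}$. An identity or inequality that holds for $k=(1,\dots,1)$ therefore holds for all $k$. Moreover, expanding $T$ in matrix units gives the operator norm bound
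\begin{equation}\label{bounded}
\norm{TK}\le C\norm T\norm K,\qquad\text{uniformly in $N$ and $k$.}
\end{equation}
For $T\ge0$, we denote by $T^{-1}$ its inverse on its range, extended by zero, and by $\det'T$ the product of its non-zero eigenvalues.

Write $Y=Y_k$. For a tuple $H$ let $\delta_HZ=(\mathrm i[Z,H_j])_{j\le d}$. The operators
\[
\delta=\delta_Y,\qquad\Delta=\delta^*\delta,\qquad\Pi=1-\delta\Delta^{-1}\delta^*,\qquad Q=\big(\partial_j\D_iV(y)\big)_{i,j}
\]
are matrices over $\B\otimes\B^{op}$, independent of $k$, and they preserve Hermitian tuples. The space $E_k=\Pi\,\M_N(\C)^d_{sa}$ is the normal space to $O_k$ at $Y$. Its dimension is $(d-1)N^2+\sum_ak_a^2$.

The operator $Q$ is the Hessian of $\Tr V$ at $Y$. The gradient $\D V$ vanishes on $\Y_N$, so $Q\delta=0$. For $k=(1,\dots,1)$, $H\in E_k$ and small $t>0$ we have $\dist(Y+tH,\Y_N)=t\norm H_2$. Definition \ref{morse}(ii) thus gives, for every $k$,
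\[
Q\ge c\,\Pi,\qquad QQ^{-1}=Q^{-1}Q=\Pi.
\]
We set
\begin{equation}\label{mab}
m_{ab}=\log{\det}'Q_{ab}-\log{\det}'\Delta_{ab}.
\end{equation}

\subsection{Trace series}

From now on, a \emph{monomial} of degree $m$ is a word $q=b_0H_{i_1}b_1\cdots H_{i_m}b_m$, where the $b_j$ are matrix units of $\B$. A product of monomials is a monomial or zero. The derivatives $\partial_i$ and $\D_i$ are taken in $H_i$.

A \emph{trace monomial} is a formal ordered product $\tr q_1\cdots\tr q_l$, with $l\ge0$ and all the $q_j$ of positive degree. For $R>0$ we give it the weight $\prod_jw_R(\deg q_j)$, where
\[
w_R(m)=\frac{R^m}{(m+1)^2}.
\]
Let $\T_R$ be the weighted $\ell^1$ space of series of trace monomials. Its norm $\norm\cdot_R$ is submultiplicative and increases with $R$. The constant term of $F\in\T_R$ is denoted by $[F]_0$.

When an operation produces the trace of a monomial of degree zero, that is, of a matrix unit $e^a_{uv}$, we replace it by the number $\eps_a\mathbf 1_{u=v}$. Here $\eps$ is a parameter in the polydisc $\mathbb D=\{\eps\in\C^r:\max_a|\eps_a|<2\}$. For $\eps=k/N$ this rule agrees with evaluation on $N\times N$ matrices. All our estimates in $\T_R$ are uniform in $\eps\in\mathbb D$. Since $(m+1)^2\le4^m$,
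\begin{equation}\label{eval}
|F(H)|\le\norm F_R\qquad\text{when }\norm H\le R/4.
\end{equation}
The denominators in $w_R$ are there to ensure the first of the two elementary inequalities
\begin{equation}\label{weights}
\sum_{a+b=m-2}w_R(a)w_R(b)\le\frac C{R^2}\,w_R(m),\qquad
w_R(m+l-2)\le\frac{4(l+1)^2}{R^2}\,w_R(m)w_R(l)\qquad(m,l\ge1).
\end{equation}

\section{Building blocks of the proofs}

\subsection{The assumption on the potential}\label{sub:ass}

Let $\mathfrak J$ be the kernel of the map $\A_d\to\B$, $P\mapsto P(y)$. The next proposition is a quantitative form of the classical stability of matrix units.

\begin{prop}\label{criterion}
Let $u_1,\dots,u_l$ be polynomials of degree at most $p$ that generate $\mathfrak J$ as a $*$-ideal. Suppose that, for each $i$, one of them is a polynomial of degree exactly $p$ in $X_i$ alone. Then there is $c>0$ such that, whenever $\Y_N\ne\emptyset$,
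\[
\sum_j\norm{u_j(X)}_2^2\ge c\dist(X,\Y_N)^2 .
\]
\end{prop}

\begin{proof}
Call the left side $\sigma^2$. In this proof the constants depend on the $u_j$ and the wells, and $A\approx A'$ means $\norm{A-A'}_2\le C\sigma$.

Write $X=X'+K$, where $K_i$ is the part of $X_i$ with eigenvalues outside a large fixed interval. The one-variable relations give $\norm K_{2m}^{2m}\le C\sigma^2$ for $1\le m\le p$. By H\"older's inequality, $X'\approx X$ and $u_j(X')\approx u_j(X)$. We may therefore assume that $\norm X\le C$. Then $P(X)\approx0$ for each fixed $P\in\mathfrak J$.

Lift the matrix units of $\B$ to polynomials $e^a_{uv}$. Choose a self-adjoint polynomial $D$ such that $D(y)$ is diagonal with distinct eigenvalues $\lambda^a_u$. Let $E^a_u$ be the spectral projection of $D(X)$ on the points whose nearest eigenvalue of $D(y)$ is $\lambda^a_u$, ties being broken arbitrarily. The polynomial $\prod(D-\lambda^a_u)$ lies in $\mathfrak J$, and modulo $\mathfrak J$ each $e^a_{uu}$ is a Lagrange polynomial in $D$. Hence $E^a_u\approx e^a_{uu}(X)$. It follows that $T^a_u=E^a_ue^a_{u1}(X)E^a_1$ satisfies
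\[
T^a_u\approx e^a_{u1}(X),\qquad (T^a_u)^*T^a_u\approx E^a_1.
\]
Round the singular values of $T^a_u$ to the nearer of $0$ and $1$. This gives a partial isometry that is $\approx T^a_u$, whose initial space has codimension at most $C\sigma^2$ in the range of $E^a_1$. For each $a$, restrict these partial isometries to the intersection of their initial spaces, and call the results $S^a_u$.

The operators $S^a_u(S^a_v)^*\approx e^a_{uv}(X)$ are exact matrix units. Their diagonal sum is a projection that is $\approx I_N$, so its corank $j$ is at most $C\sigma^2$. Modulo $\mathfrak J$, each $X_i$ is a linear combination of the $e^a_{uv}$. Thus, up to conjugation, $X\approx Y_k\oplus0_j$ for some $k$.

If $j=0$ we are done, so assume $j\geq 1$, which forces $\sigma\ge c$. Let $C_0$ be such that $\I_m\ne\emptyset$ for every multiple $m\ge C_0$ of $n_0$. If $N<C_0$, then $\dist(X,\Y_N)\le C\le C'\sigma$. Otherwise, remove a bounded number of blocks from $Y_k$ so that the complement has dimension at least $C_0$, and fill this complement with wells. This changes the tuple by at most $C\sqrt j\le C'\sigma$.
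\end{proof}

\begin{ex}\label{examples}
Proposition \ref{criterion} shows that the following potentials are Morse.

(a) \emph{Arbitrary wells.} Choose $m$ such that the words of degree less than $m$ in $y$ span $\B$. The elements of $\mathfrak J$ of degree at most $m$ then generate $\mathfrak J$. Take a basis $(u_j)$ of them, and real monic polynomials $P_i$ of degree $p>m$ with $P_i(y_i)=0$. Then $V=\sum_iP_i(X_i)^2+\sum_ju_j^*u_j$ is Morse, with the prescribed wells.

(b) \emph{Perturbations.} Let $V'$ be self-adjoint, with $\Tr V'\ge0$ in all dimensions and $\Tr V'(X)=0$ for some tuple $X$. Let $V$ be given by (a) for the irreducible components of $X$, with $2p>\deg V'$. Then $V'+tV$ is Morse for every $t>0$.

(c) \emph{Commutator models}, as in \cite{KZ,GM2}. Take $V=\sum_iV_i(X_i)-\lambda\sum_{i<j}[X_i,X_j]^2$ with $\lambda>0$. Here each $V_i\ge0$ has degree $2p\ge4$ and has real zeros, all of order two. The wells are the points of the product of the zero sets. If $\pi_i$ is the monic polynomial with simple roots at the real zeros of $V_i$, the relations are the commutators, $\pi_i(X_i)$ and $X_i^{p-\deg\pi_i}\pi_i(X_i)$.

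(d) \emph{The $ABAB$ model} \cite{KZJ} with negative mass. For $0<|b|<1$ and $a=1/(1-|b|)$, take
\[
V=\tfrac14(X_1^4+X_2^4)-\tfrac12(X_1^2+X_2^2)-\tfrac b4\big((X_1X_2)^2+(X_2X_1)^2\big)+\tfrac a2 .
\]
With $u_i=X_i^2-a$ for $i=1,2$ and $u_3=X_1X_2-\operatorname{sign}(b)X_2X_1$, one has
\[
4\Tr V=\Tr\big(u_1^2+u_2^2-2|b|u_1u_2+|b|u_3^*u_3\big).
\]
There are four scalar wells if $b>0$. If $b<0$ there is one well, proportional to a pair of Pauli matrices.
\end{ex}

\subsection{Coordinates around the minima}

For the sake of Section 6 we allow one more term in the action. If $\lambda_1,\dots,\lambda_N$ are the eigenvalues of $X_1$, and $s\in\R$, put
\begin{equation}\label{action}
\mathcal S(X)=N\Tr(\beta V+W)(X)+s\Lambda(X),\qquad
\Lambda(X)=\sum_{u,v}\log\big(1+(\lambda_u-\lambda_v)^2\big).
\end{equation}
We define $Z_N$ and $\mu_N$ with $e^{-\mathcal S}$ in place of the integrand of \eqref{model}. Theorem \ref{main} concerns $s=0$. We assume throughout that
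\[
\kappa=(1+|W|+|s|)/\beta
\]
is smaller than a constant depending only on $V$. This determines $c_0$ and $\beta_0$.

Fix $k\in\I_N$ and $Y=Y_k$. The Voronoi cell of $Y$ and the Jacobian are
\[
\CC_k=\big\{H\in\M_N(\C)^d_{sa}:\dist(Y+H,\Y_N)=\norm H_2\big\},\qquad J(H)=\det\big(1+\Delta^{-1}\delta^*\delta_H\big).
\]

\begin{lemma}\label{cell}
The set $\CC_k$ is a closed convex subset of $E_k$. It contains $\{H\in E_k:\norm H\le\eta_0\}$, where $\eta_0>0$ depends only on $V$. The function $J$ is non-negative and log-concave on $\CC_k$. For every unitarily invariant $f\ge0$,
\begin{equation}\label{coarea}
\int_{k(X)=k}f(X)\,dX=\vol(O_k)\int_{\CC_k}f(Y+H)J(H)\,dH.
\end{equation}
\end{lemma}

\begin{proof}
The cell is defined by the linear inequalities $2\langle H,K\rangle\le\norm K_2^2$, for $Y+K\in\Y_N$. It is therefore closed and convex. It lies in $E_k$ by the first order condition for a nearest point.

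Let $Y+K\in\Y_N$. Then $\norm K\le C$ and $\D V(Y+K)=\D V(Y)=0$. Hence $QK$ is a sum of a bounded number of words that contain at least two factors $K$, and $\norm{QK}_1\le C\norm K_2^2$. For $H\in E_k$, \eqref{bounded} gives
\[
|\langle H,K\rangle|=|\langle Q^{-1}H,QK\rangle|\le C\norm H\norm K_2^2 .
\]
This proves the claim about $\eta_0$.

Let $S_H$ be the shape operator of $O_k$ at $Y$ in the normal direction $H$. It is symmetric, and linear in $H$. The Hessian at $Y$ of $Y'\mapsto\frac12\norm{Y+H-Y'}_2^2$ on $O_k$ is $1-S_H$. Thus $1-S_H\ge0$ on $\CC_k$, and $\det(1-S_H)$ is log-concave there. Differentiating the normal field $e^{\mathrm itZ}He^{-\mathrm itZ}$ gives $-S_H\delta Z=(1-\Pi)\delta_HZ$. So $-S_H=(1-\Pi)\delta_H\Delta^{-1}\delta^*$, and the identity $\det(1+AB)=\det(1+BA)$ yields $\det(1-S_H)=J(H)$.

Finally, $\det(1-S_H)$ is the Jacobian at $(Y,H)$ of the map $(Y',H')\mapsto Y'+H'$ on the normal bundle of $O_k$. Nearest points are unique almost everywhere, so the area formula and unitary invariance give \eqref{coarea}.
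\end{proof}

We are led to study $\Phi(H)=\mathcal S(Y+H)-\log J(H)$ on $\CC_k$.

\begin{lemma}\label{series}
There is $R_1>0$, depending only on $V$, such that for $H\in E_k$ with $\norm H\le R_1/8$,
\begin{gather}
\Phi(H)=\Phi(0)+\frac{\beta N}2\langle H,QH\rangle+\beta N^2U(H),\label{Phi}\\
\norm{\nabla\Phi(H)-\beta NQH}\le C\beta N\big(\norm H^2+\kappa\big).\label{grad}
\end{gather}
Here $U=U^\circ+\beta^{-1}U'$ is a trace series without constant term. The series $U^\circ$ is a combination of single traces whose coefficients do not depend on $N$ or $k$. The coefficients of $U'$ are fixed affine functions of $\eps=k/N$. For $R\le R_1$,
\[
\norm{U^\circ}_R\le C(R^3+\kappa R),\qquad\norm{U'}_R\le C(1+|s|)R.
\]
\end{lemma}

\begin{proof}
Let $U^\circ$ consist of the terms of degree at least three in $\tr V(y+H)$ and of the terms of positive degree in $\beta^{-1}\tr W(y+H)$. It remains to expand
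\[
U'=N^{-2}\big(s\Lambda(Y+H)-s\Lambda(Y)-\log J(H)\big).
\]
The operator $\Delta^{-1}\delta^*\delta_H$ is the action of a fixed finite combination of tensors $q\otimes q'$ of total degree one. Expanding $\log\det$ in traces of powers, we find that the part of degree $m$ of $N^{-2}\log J$ is a combination of terms $\tr q\tr q'$ whose coefficients have total modulus at most $C^m$. The same argument applies to
\[
\Lambda(Y+H)-\Lambda(Y)=\log\det\big(1+(1+D^2)^{-1}(DD'+D'D+D'^2)\big),
\]
where $D=Y_1\otimes1-1\otimes Y_1$ and $D'=H_1\otimes1-1\otimes H_1$. This gives \eqref{Phi} and the norm bounds, for $R_1$ small. The gradient of a trace monomial of total degree $m$ has operator norm at most $m\norm H^{m-1}/N$. Summing, and applying \eqref{bounded} to $\Pi$, we get \eqref{grad}.
\end{proof}

\subsection{Reduction to a convex model}

In the following inequality only $A$ is small. The point $H$ is anywhere in the cell.

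\begin{prop}\label{support}
There are $\eta,c_1>0$, depending only on $V$, such that the following holds with $B=\{A\in E_k:\norm A\le\eta\}$. For all $A\in B$ and $H\in\CC_k$,
\[
\Phi(H)\ge\Phi(A)+\langle\nabla\Phi(A),H-A\rangle+c_1\beta N\norm{H-A}_2^2 .
\]
\end{prop}

\begin{proof}
Take $\eta\le\min(1,\eta_0/3,R_1/8)$. Put $K=H-A$ and $\psi=\norm K_2^2+\norm K_{2p}^{2p}$, so that $\norm K_m^m\le\psi$ for $2\le m\le2p$. By Lemma \ref{cell}, $-3A\in\CC_k$. By convexity, $\frac34K=\frac34H+\frac14(-3A)$ also lies in $\CC_k$. Therefore
\[
\dist(Y+K,\Y_N)\ge\tfrac34\norm K_2-\tfrac14\norm K_2,
\]
and Definition \ref{morse}(ii) gives $\Tr V(Y+K)\ge c\norm K_2^2$.

As a polynomial in $K$, $\Tr V(Y+K)$ has no constant or linear term. Definition \ref{morse}(i), with the inequalities of H\"older and Young, then gives $\Tr V(Y+K)\ge c\norm K_{2p}^{2p}-C\norm K_2^2$. A convex combination of the two bounds yields
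\begin{equation}\label{peierls}
\Tr V(Y+K)\ge c\,\psi .
\end{equation}

We now bound the first order Taylor remainder, from $A$ to $A+K$, of each term of $\Phi$.
\begin{itemize}
\item For $\Tr V(Y+\cdot)$, it is the sum of the words in $Y,A,K$ with at least two factors $K$. Those without a factor $A$ add up to $\Tr V(Y+K)$. The others contribute at most $C\eta\psi$ in modulus. By \eqref{peierls}, the remainder is at least $c\psi/2$ if $\eta$ is small.
\item For $\Tr W(Y+\cdot)$, its modulus is at most $C|W|\psi$.
\item The functions $x^2\pm\log(1+x^2)$ are convex, and so are the associated trace functions \cite[Lemma 4.4.12]{AGZ}. The remainder for $\Lambda$ thus has modulus at most $\Tr(K_1\otimes1-1\otimes K_1)^2\le2N\psi$.
\item For $-\log J$ it is non-negative, by Lemma \ref{cell}.
\end{itemize}
The total is at least $\beta N(c/2-C\kappa)\psi$, and $\kappa$ is small.
\end{proof}

Define, on the whole of $E_k$,
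\[
\widetilde\Phi(H)=\max_{A\in B}\Big(\Phi(A)+\langle\nabla\Phi(A),H-A\rangle+c_1\beta N\norm{H-A}_2^2\Big).
\]
The function $\widetilde\Phi-c_1\beta N\norm\cdot_2^2$ is a maximum of affine functions, hence convex. By Proposition \ref{support},
\begin{equation}\label{minorant}
\widetilde\Phi\le\Phi\ \text{ on }\CC_k,\qquad\widetilde\Phi=\Phi\ \text{ on }B.
\end{equation}
Moreover, \eqref{grad} holds for $\widetilde\Phi$ almost everywhere on $E_k$, with a larger constant. Indeed, at a point of differentiability $\nabla\widetilde\Phi(H)=\nabla\Phi(A)+2c_1\beta N(H-A)$ for some $A\in B$. For $\norm H\ge\eta$, both this tuple and $\beta NQH$ have operator norm at most $C\beta N\norm H^2$.

For $t\in[0,1]$, let $\nu_t\propto e^{-\Phi_t}$ be the probability measure on $E_k$ defined by
\[
\Phi_t(H)=(1-t)\frac{\beta N}2\langle H,QH\rangle+t\big(\widetilde\Phi(H)-\Phi(0)\big).
\]
Each $\Phi_t$ satisfies \eqref{grad} almost everywhere, and $\Phi_t-c\beta N\norm\cdot_2^2$ is convex.

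\begin{prop}\label{local}
There is $M$, depending only on $V$, such that for all $t\in[0,1]$ and $u\ge1$,
\begin{equation}\label{tail}
\nu_t\big(\norm H>M(\kappa+u\beta^{-1/2})\big)\le e^{-Nu^2}.
\end{equation}
Consequently,
\begin{equation}\label{sandwich}
(1-e^{-N})\int_{E_k}e^{-\widetilde\Phi}\le\int_{\CC_k}e^{-\Phi}\le\int_{E_k}e^{-\widetilde\Phi}.
\end{equation}
\end{prop}

\begin{proof}
Add $\frac12\lambda\beta N\norm H_2^2$ to $\Phi_t$, with $\lambda\ge0$. Let $\nu$ be the resulting measure and $\bar H_\lambda$ its mean. Apply \eqref{conc} to $\langle v,H_iv\rangle$, where $v$ runs over a $\frac14$-net of the unit sphere of $\C^N$ with at most $81^N$ points. This gives
\begin{equation}\label{net}
\nu\big(\norm{H-\bar H_\lambda}>u\big)\le2d\cdot81^Ne^{-c\beta Nu^2}.
\end{equation}
In particular $\nu[\norm H^2]\le2\norm{\bar H_\lambda}^2+C/\beta$.

The gradient of the potential of $\nu$ has mean zero. By \eqref{grad}, and since $1/\beta\le\kappa$, we obtain $\norm{(Q+\lambda)\bar H_\lambda}\le C(\norm{\bar H_\lambda}^2+\kappa)$. By \eqref{bounded}, the inverse of $Q+\lambda$ on $E_k$ is bounded for the operator norm, uniformly in $\lambda$. Hence $x(\lambda)=\norm{\bar H_\lambda}$ satisfies
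\[
x(\lambda)\le C\big(x(\lambda)^2+\kappa\big).
\]
So $x$ avoids the interval $(2C\kappa,1/(2C))$, which is non-empty for small $\kappa$. For fixed $N$, the function $x$ is continuous and tends to zero at infinity. Therefore $x(0)\le2C\kappa$, and \eqref{tail} follows from \eqref{net}.

For small $\kappa$, \eqref{tail} gives $\nu_1(B)\ge1-e^{-N}$. Since $B\subset\CC_k$, \eqref{sandwich} follows from \eqref{minorant}.
\end{proof}

\subsection{The master equation}

To a monomial $q$ of degree $m\ge1$ we associate the vector field
\[
\xi^q=\frac1m\,Q^{-1}\D q .
\]
Its components are combinations of monomials of degree $m-1$, with coefficients of total modulus at most $C$. It acts on trace series as the derivation determined by $\xi^q\cdot\tr q'=\sum_i\tr(\xi^q_i\,\D_iq')$. Define linear operators by $\K_t1=\LL1=0$ and, for a trace monomial with first factor $\tr q$,
\[
\K_t(\tr q\cdot F)=\Big(\frac1\beta\sum_i(\tr\otimes\tr)(\partial_i\xi^q_i)-t\,\xi^q\cdot U\Big)F,\qquad
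\LL(\tr q\cdot F)=\frac1\beta\,\xi^q\cdot F .
\]
They are polynomial functions of $\eps$, and do not otherwise depend on $N$ or $k$.

\begin{lemma}\label{norms}
If $R'<R$, then $\LL$ is bounded from $\T_R$ to $\T_{R'}$. For $R\le R_1/2$, the norm of $\K_t$ on $\T_R$ is at most
\begin{equation}\label{Knorm}
C\Big(\frac1{\beta R^2}+R+\frac\kappa R\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be a trace monomial of total degree $l$. The second inequality in \eqref{weights} gives
\[
\norm{\xi^q\cdot F}_R\le CR^{-2}\,l^3\,w_R(m)\norm F_R .
\]
Since $l^3(R'/R)^l$ is bounded, this proves the claim about $\LL$. It also gives $\norm{\xi^q\cdot U}_R\le CR^{-2}w_R(m)\norm U_{2R}$. The first inequality in \eqref{weights} gives $\norm{(\tr\otimes\tr)(\partial_i\xi_i^q)}_R\le CR^{-2}w_R(m)$. We conclude with Lemma \ref{series}.
\end{proof}

Fix a small $R_0\le\eta$, depending only on $V$. We then take $\kappa$ so small that \eqref{Knorm} is at most $1/2$ for all $R\in[R_0,2R_0]$, and that $M(\kappa+\beta^{-1/2})< R_0/8$. On these spaces, $\RR_t=\sum_{j\ge0}\K_t^j$ has norm at most $2$. Put
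\[
\chi(H)=\min\big(1,(2-8\norm H/R_0)_+\big),\qquad\langle F\rangle_t=\nu_t[\chi F].
\]
By \eqref{eval}, $|\langle F\rangle_t|\le\norm F_{R_0}$.

\begin{theorem}\label{master}
Let $\eps=k/N$ and $R\in(R_0,2R_0]$. For $F\in\T_R$,
\begin{equation}\label{mastereq}
\Big\langle\Big(1-\K_t-\frac{\LL}{N^2}\Big)F\Big\rangle_t=[F]_0+O\big(e^{-N}\norm F_{R_0}\big).
\end{equation}
Consequently, for $F\in\T_{2R_0}$ and $h\ge0$, uniformly in $t\in[0,1]$ and $k\in\I_N$,
\begin{equation}\label{iter}
\langle F\rangle_t=\sum_{g=0}^hN^{-2g}\big[\RR_t(\LL\RR_t)^gF\big]_0+O\big(N^{-2h-2}\norm F_{2R_0}\big).
\end{equation}
\end{theorem}

\begin{proof}
For $F=1$, \eqref{mastereq} follows from \eqref{tail}. By linearity and continuity, it remains to treat a trace monomial $F=\tr q\cdot F'$. The field $\xi=\xi^q(H)$ takes its values in $\Pi\,\M_N(\C)^d$, the complexification of $E_k$. We extend derivatives and divergence to such fields by complex linearity. The differential of $\xi$ has its range in this subspace, so its trace on the subspace equals its trace on $\M_N(\C)^d$. Thus, for $H\in E_k$,
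\[
\operatorname{div}\xi=N^2\sum_i(\tr\otimes\tr)(\partial_i\xi_i),\qquad
\langle QH,\xi\rangle=\frac1m\langle H,\D q\rangle=N\tr q .
\]
On the support of $\chi$ we have $\Phi_t=\frac{\beta N}2\langle H,QH\rangle+t\beta N^2U$. Divide the identity $\int\operatorname{div}(\chi F'e^{-\Phi_t}\xi)=0$ by $\beta N^2\int e^{-\Phi_t}$. This gives
\[
\langle F\rangle_t=\langle\K_tF\rangle_t+N^{-2}\langle\LL F\rangle_t+\frac1{\beta N^2}\,\nu_t\big[F'\,\xi\cdot\chi\big].
\]
The function $\chi$ is $8/R_0$-Lipschitz for the operator norm, and its derivative vanishes unless $R_0/8\le\norm H\le R_0/4$. By \eqref{eval} and \eqref{tail}, the last term is $O(e^{-N}\norm F_{R_0})$.

Applying \eqref{mastereq} to $\RR_tF$, we get
\[
\langle F\rangle_t=[\RR_tF]_0+N^{-2}\langle\LL\RR_tF\rangle_t+O(e^{-N}\norm F_R).
\]
We iterate this $h+1$ times, along radii that decrease from $2R_0$ to $R_0$, and obtain \eqref{iter}.
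\end{proof}

\section{The proof of Theorems \ref{main} and \ref{theta}}

\subsection{The expansion at fixed multiplicities}

For $\eps\in\mathbb D$ and $P\in\A_d$, define
\begin{equation}\label{coef}
f_g(\eps)=-\beta\int_0^1\big[\RR_t(\LL\RR_t)^gU\big]_0\,dt,\qquad
\alpha_g(\eps,P)=\big[\RR_1(\LL\RR_1)^g\tr P(y+H)\big]_0 .
\end{equation}
The series defining $\RR_t$ converges uniformly, so these functions are holomorphic on $\mathbb D$ and continuous in $W$. Let $\ell$ be the quadratic form such that $\Lambda(Y_k)=N^2\ell(k/N)$.

\begin{prop}\label{sector}
For the action \eqref{action}, formulas \eqref{exp1} and \eqref{exp2} hold, provided that $-s\ell(\eps)$ is added to \eqref{F0}. Conditionally on $k(X)=k$:
\begin{itemize}
\item[(i)] with probability at least $1-e^{-N}$, $X$ is within $M(\kappa+\beta^{-1/2})$ of $O_k$ in operator norm;
\item[(ii)] for each $u>0$, the event $|\tr P(X)-\alpha_0(k/N,P)|>u$ has probability $O(e^{-N})$.
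\end{itemize}
\end{prop}

\begin{proof}
By \eqref{coarea} and \eqref{sandwich},
\[
Z_N\,\mu_N\big(k(X)=k\big)=\Big(\frac N{2\pi}\Big)^{dN^2/2}\vol(O_k)\,e^{-\Phi(0)+O(e^{-N})}\int_{E_k}e^{-\Phi_1},
\]
and $\Phi(0)=N\sum_ak_a\Tr W(\rho_a)+sN^2\ell(k/N)$. By \eqref{grad}, $|\Phi_1-\Phi_0|\le C\beta N^2(1+\norm H^3)$. We differentiate in $t$ and use \eqref{tail}, then \eqref{iter}:
\[
\log\frac{\int e^{-\Phi_1}}{\int e^{-\Phi_0}}=-\beta N^2\int_0^1\langle U\rangle_t\,dt+O(N^2e^{-N/2})=\sum_{g=0}^hN^{2-2g}f_g(k/N)+O(N^{-2h}).
\]
Letting $N\to\infty$ with $k/N$ fixed shows that the $f_g$ are real at the rational points of $\Sigma$, hence on $\Sigma$.

The remaining factors are explicit. For the Hilbert--Schmidt metric, $U(m)$ has volume $v(m)=(2\pi)^{m(m+1)/2}/\prod_{j<m}j!$. The stabilizer of $Y_k$ is $\prod_aI_{n_a}\otimes U(k_a)$. Therefore
\[
\vol(O_k)=\frac{v(N)\,({\det}'\Delta)^{1/2}}{\prod_an_a^{k_a^2/2}v(k_a)},\qquad
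\int_{E_k}e^{-\Phi_0}=\Big(\frac{2\pi}{\beta N}\Big)^{\frac12\dim E_k}({\det}'Q)^{-1/2}.
\]
Now $v(m)=(2\pi/m)^{m^2/2}e^{3m^2/4}/\omega(m)$ and $\log(\det'Q/\det'\Delta)=\sum_{a,b}m_{ab}k_ak_b$. Multiplying the factors gives \eqref{exp1}.

Conditionally on $k(X)=k$, the tuple $X$ is conjugate to $Y+H$, where $H$ has law $\nu\propto e^{-\Phi}\mathbf 1_{\CC_k}$. By \eqref{minorant} and \eqref{sandwich}, $\nu\le(1-e^{-N})^{-1}\nu_1$ everywhere and $\nu\ge\nu_1$ on $B$. With \eqref{tail}, this gives (i), and also
\[
\nu[\tr P(Y+H)]=\langle\tr P(y+H)\rangle_1+O(e^{-N/2}).
\]
So \eqref{exp2} follows from \eqref{iter}. Finally, $\tr P(Y+H)$ is $O(N^{-1/2})$-Lipschitz on the convex set $B$. Compose it with the nearest point projection onto $B$, and apply \eqref{conc} under $\nu_1$ to its real and imaginary parts. This proves (ii).
\end{proof}

\begin{lemma}\label{f0}
The following bounds hold on $\mathbb D$, for large $\beta$.
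\begin{itemize}
\item[(i)] If $s=0$, then $f_0$ differs from a linear function of $\eps$ by at most $C$.
\item[(ii)] If $|W|+|s|\le\beta^{1/4}$, then $|f_0|\le C\beta^{-1/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\K_t^\circ1=0$ and $\K_t^\circ(\tr q\cdot F)=-t(\xi^q\cdot U^\circ)F$. The proof of Lemma \ref{norms} shows that, on $\T_{R_0}$, $\norm{\K_t^\circ}\le1/2$ and $\norm{\K_t-\K_t^\circ}\le C/\beta$. Also $\norm{U-U^\circ}_{R_0}\le C/\beta$. Hence $f_0$ differs by at most $C$ from
\[
-\beta\int_0^1\sum_{j\ge0}\big[(\K_t^\circ)^jU^\circ\big]_0\,dt .
\]
The operator $\K_t^\circ$ kills constants. It maps a single trace to a combination of single traces with coefficients independent of $\eps$, plus a constant that is linear in $\eps$. The displayed quantity is therefore linear in $\eps$.

(ii) Take $R=A\beta^{-1/2}$, with $A$ a large constant. Since $\kappa\le2\beta^{-3/4}$, the bound \eqref{Knorm} is at most $1/2$. Thus $|f_0|\le2\beta\norm U_R\le C\beta(R^3+\kappa R)\le C\beta^{-1/4}$.
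\end{proof}

\subsection{The sum over the multiplicities}

The classical expansion of the Barnes function reads
\begin{equation}\label{barnes}
\log\omega(m)=-\frac1{12}\log m+\zeta'(-1)+\sum_{g=2}^h\frac{B_{2g}}{2g(2g-2)}\,m^{2-2g}+O(m^{-2h}).
\end{equation}
In particular, $\omega(m)(1+m)^{1/12}$ is bounded above and below by positive constants.

\begin{proof}[Proof of Theorem \ref{main}]
Formulas \eqref{exp1} and \eqref{exp2} are contained in Proposition \ref{sector}. The second derivative of the $a$-th summand in \eqref{F0} is $\log(\eps_a/(\beta n_a))\le-\log\beta$. By Lemma \ref{f0}(i) and Cauchy's estimates, the Hessian of $f_0$ on $\Sigma$ is bounded by $C$. For large $\beta_0$, the Hessian of $F_0$ in the relative interior of $\Sigma$ is thus at most $-2$. So $F_0$ is strictly concave, and
\begin{equation}\label{concave}
F_0(\eps)\le F_0(\eps^*)-|\eps-\eps^*|^2\qquad(\eps\in\Sigma).
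\end{equation}

Let $N$ be a large multiple of $n_0$. There is $k\in\I_N$ with $|k-N\eps^*|\le C$: start from $\lfloor(N-C_0)\eps_a^*\rfloor$, with $C_0$ as in the proof of Proposition \ref{criterion}, and fill the remaining dimensions. The set $\I_N$ has at most $(N+1)^r$ elements. Summing \eqref{exp1} therefore gives $N^{-2}\log Z_N\to F_0(\eps^*)$. By \eqref{concave}, for each $u>0$ the event $|k(X)/N-\eps^*|>u$ has probability at most $e^{-N^2u^2/2}$ when $N$ is large. The convergence of $\tr P(X)$ now follows from \eqref{exp2}, Proposition \ref{sector}(ii) and the Borel--Cantelli lemma.

Every $N$ lies between two consecutive multiples of $n_0$. To obtain the limit of the free energy along all the integers, it is thus enough to prove that
\begin{equation}\label{border}
\log Z_{N+1}\ge\log Z_N-o(N^2).
\end{equation}
In the rest of the proof, constants may depend on $\mathcal U$. Since $c_0$ is small, $\Tr\mathcal U(X)\ge c\norm X_{2p}^{2p}-CN$. Comparison with the GUE on $\{\norm X\le3\}$ gives $Z_N\ge e^{-CN^2}$. Hence, for $C'$ large, the set $\{\norm X_{2p}^{2p}\le C'N\}$ has $\mu_N$-measure at least $1/2$.

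Take $X$ in this set. Let $K\in\M_{N+1}(\C)^d_{sa}$ be supported on the last row and column, with $\norm K_2\le1$. Then $\norm K_1\le C$ and $\norm X\le CN^{1/(2p)}$, so
\[
(N+1)\Tr\mathcal U\big((X\oplus0)+K\big)\le N\Tr\mathcal U(X)+CN^{2-1/(2p)}.
\]
The volume of the set of such $K$ and the change in the prefactor of \eqref{model} are both $e^{O(N\log N)}$. Integrating over $X$ and $K$ gives \eqref{border}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theta}]
The positivity of the $\eps^*_a$ for fixed $W$ and large $\beta$ follows from Corollary \ref{planch}, whose proof below does not use the present theorem. Put $x=k-N\eps^*$, so that $\sum_an_ax_a=0$. By \eqref{exp1} and \eqref{concave}, the terms with $|x|>\log N$ contribute $O(N^{-j})e^{N^2F_0(\eps^*)}$ to $Z_N$, for every $j$. Their contribution to each $\Theta_N(p_i)$ is $O(N^{-j})$ as well.

If $|x|\le\log N$, all the $k_a$ are of order $N$. By \eqref{barnes}, the right side of \eqref{exp1} is then
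\[
N^{-\frac{r-1}{12}}\exp\Big(\sum_{g=0}^{h+1}N^{2-2g}F_g(\eps^*+x/N)+O(N^{-2h-2})\Big).
\]
Since $\eps^*$ is an interior maximizer, $F_0^{(1)}(x)=0$. By Taylor's formula, the last expression equals
\[
N^{-\frac{r-1}{12}}e^{N^2F_0(\eps^*)+F_1(\eps^*)}\,e^{\frac12F_0^{(2)}(x)}\Big(\sum_{j=0}^h\frac{p_j(x)}{N^j}+O\Big(\frac{(1+|x|)^{3h+3}}{N^{h+1}}\Big)\Big).
\]
We sum over $x$, using $F_0^{(2)}(x)\le-2|x|^2$. The bounds on $\Theta_N(1)$ hold because $x$ runs over a translate of a fixed lattice of full rank in the hyperplane $\sum_an_ax_a=0$.
\end{proof}

\section{Proof of Corollaries \ref{planch} and \ref{entropy}}

\subsection{Application to the zero temperature limit}

\begin{proof}[Proof of Corollary \ref{planch}]
Let $\eps^0_a=n_a/\sum_bn_b^2$. On $\Sigma$ we have $|\eps|^2=|\eps^0|^2+|\eps-\eps^0|^2$. By \eqref{F0}, Lemma \ref{f0}(ii) and Cauchy's estimates, the function $F_0(\eps)+\frac12|\eps|^2\log\beta$ is $C(1+|W|)$-Lipschitz on $\Sigma$. The inequality $F_0(\eps^*)\ge F_0(\eps^0)$ therefore gives $|\eps^*-\eps^0|\le C(1+|W|)/\log\beta$. By Proposition \ref{sector}(i), $\tau(P)=\sum_a\eps^*_a\Tr P(\rho_a)+O(\beta^{-1/2})$.
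\end{proof}

\subsection{Application to free entropy}

Let $\Gamma_R(m,N,\gamma)$ be the set of $X\in\M_N(\C)^d_{sa}$ such that $\norm X\le R$ and $|\tr q(X)-\tau(q)|<\gamma$ for all words $q$ of length at most $m$. With $\mathbb P$ the law of $d$ independent GUE matrices,
\[
\chi_g(\tau)=\sup_R\inf_{m,\gamma}\limsup_{N\to\infty}N^{-2}\log\mathbb P\big(\Gamma_R(m,N,\gamma)\big).
\]

\begin{proof}[Proof of Corollary \ref{entropy}]
Let $m\ge2p$ and $\Gamma=\Gamma_R(m,N,\gamma)$. Comparing the two densities on $\Gamma$ gives
\[
\mathbb P(\Gamma)=Z_N\,\mu_N(\Gamma)\exp\Big(N^2\Big(\tau(\beta V+W)-\frac12\sum_i\tau(X_i^2)+O(\gamma)\Big)\Big).
\]
The upper bound follows from Theorem \ref{main} and $\mu_N(\Gamma)\le1$. For large $R$, Theorem \ref{main} and Proposition \ref{sector}(i) show that $\mu_N(\Gamma)\to1$ along the multiples of $n_0$. This gives the lower bound along these integers. For $j<n_0$, border the elements of $\Gamma$ by $j$ rows and columns, as in the proof of \eqref{border}. For large $N$ this produces elements of $\Gamma_{R+1}(m,N+j,2\gamma)$, and changes the Gaussian measure by a factor $e^{O(N\log N)}$. The lower bound thus holds for the $\liminf$ over all $N$.
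\end{proof}

\section{The case of competing phases}

We now prove Theorem \ref{parity}. Auxiliary Gaussian matrices will penalize mixtures of wells, and so create two phases with the same free energy. One of them is made of $2\times2$ blocks, and is available only in even dimension.

\begin{proof}[Proof of Theorem \ref{parity}]
Let $V(X_1,X_2)$ be the potential of Example \ref{examples}(a) for the wells
\[
\rho_1=(2,1),\qquad\rho_2=(2,-1),\qquad
\rho_3=\left(\begin{pmatrix}1&0\\0&-1\end{pmatrix},\begin{pmatrix}0&1\\1&0\end{pmatrix}\right).
\]
Take $\beta$ large and $s=\lceil(\log\beta)^2\rceil$. For a real $w$ with $|w|\le s$, consider the potential in $2+2s$ variables
\[
\mathcal U=\beta V(X_1,X_2)+wX_1+\frac12\sum_{j=1}^{2s}\big(T_j^2-[X_1,T_j]^2\big).
\]
Apart from the commutators, $\mathcal U$ is the sum of $\beta X_1^{2p}+\beta X_2^{2p}+\frac12\sum_jT_j^2$ and of a polynomial in $X_1,X_2$ of degree less than $2p$. By \cite[Theorem 2.5]{GM2}, such a potential is trapping, and it remains so when positive multiples of the $-[X_1,T_j]^2$ are added.

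In an eigenbasis of $X_1$ we have $\Tr(T^2-[X_1,T]^2)=\sum_{u,v}(1+(\lambda_u-\lambda_v)^2)|T_{uv}|^2$. Integrating out the $T_j$ shows that $(X_1,X_2)$ has the action \eqref{action}, with $W=wX_1$. Proposition \ref{sector} and Lemma \ref{f0}(ii) apply.

Put $\theta=\eps_1+\eps_2$, so that $\eps_3=(1-\theta)/2$. The first matrix of $Y_k$ has eigenvalues $2,1,-1$ in proportions $\theta,\eps_3,\eps_3$. Hence
\[
\ell(\eps)=b\,\theta(1-\theta)+\tfrac12(1-\theta)\log5,\qquad b=\log20-\tfrac12\log5>2 .
\]
Let $\varphi(\theta)$ be the maximum of $F_0$, including the term $-s\ell$, over the points of $\Sigma$ with $\eps_1+\eps_2=\theta$. By \eqref{F0} and Lemma \ref{f0}(ii),
\[
\varphi(\theta)=-sb\,\theta(1-\theta)+\gamma\theta+a_w(\theta),\qquad\gamma=\tfrac s2\log5-2w,
\]
where $a_w$ is continuous in $w$ and is Lipschitz in $\theta$ with constant $L=C\log\beta$. The interval $|\gamma|\le L$ lies within the range $|w|\le s$. By the intermediate value theorem we can choose $w$ such that $|\gamma|\le L$ and $\varphi(0)=\varphi(1)$. Since $s\ge2L+1$ for large $\beta$,
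\[
\varphi(\theta)\le\varphi(0)-(s-2L)\min(\theta,1-\theta)\le\varphi(0)-\min(\theta,1-\theta).
\]
We fix $\beta$ and $w$, and compare the contributions to $e^{-N^2\varphi(0)}Z_N$ by means of \eqref{exp1} and \eqref{barnes}.
\begin{itemize}
\item If $0<\theta<1$, then $\min(\theta,1-\theta)\ge1/N$. All these $k$ together contribute $O(N^3e^{-N})$.
\item The value $\theta=0$ means $k=(0,0,N/2)$, and occurs only for even $N$. Its contribution is bounded above and below by positive constants.
\item On the edge $\theta=1$, the explicit terms of $F_0$ that contain $s$ or $w$ are constant. As in Sections 4 and 5, $F_0$ is strongly concave on this edge, and its maximizer $\eps'$ is close to $(\frac12,\frac12,0)$. The edge thus contributes an amount of exact order $N^{-1/12}$, concentrated on $k/N=\eps'+o(1)$.
\end{itemize}
Therefore $k(X)/N$ tends in probability to $(0,0,\frac12)$ along the even integers, and to $\eps'$ along the odd integers. By Proposition \ref{sector}(ii), $\tr X_1$ converges in probability to a constant along each of them. By Proposition \ref{sector}(i), the two limits are within $M(\kappa+\beta^{-1/2})<1$ of $0$ and of $2$ respectively, so they are different.
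\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.
\bibitem{BAG} G. Ben Arous and A. Guionnet. Large deviations for Wigner's law and Voiculescu's non-commutative entropy. \emph{Probab. Theory Related Fields} 108, 1997.
\bibitem{BDE} G. Bonnet, F. David and B. Eynard. Breakdown of universality in multi-cut matrix models. \emph{J. Phys. A} 33, 2000.
\bibitem{BoG} G. Borot and A. Guionnet. Asymptotic expansion of matrix models in the multi-cut regime. \emph{Forum Math. Sigma} 12, 2024.
\bibitem{BGK} G. Borot, A. Guionnet and K. K. Kozlowski. Large-$N$ asymptotic expansion for mean field models with Coulomb gas interaction. \emph{Int. Math. Res. Not.}, 2015.
\bibitem{BIPZ} E. Br\'ezin, C. Itzykson, G. Parisi and J.-B. Zuber. Planar diagrams. \emph{Comm. Math. Phys.} 59, 1978.
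\bibitem{Ch} S. Chatterjee. Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit. \emph{Comm. Math. Phys.} 366, 2019.
\bibitem{CJ} S. Chatterjee and J. Jafarov. The $1/N$ expansion for $SO(N)$ lattice gauge theory at strong coupling. arXiv:1604.04777.
\bibitem{DGKV} R. Dijkgraaf, S. Gukov, V. A. Kazakov and C. Vafa. Perturbative analysis of gauged matrix models. \emph{Phys. Rev. D} 68, 2003.
\bibitem{Ey} B. Eynard. Large $N$ expansion of convergent matrix integrals, holomorphic anomalies, and background independence. \emph{J. High Energy Phys.}, 2009.
\bibitem{Gu} A. Guionnet. First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models. \emph{Comm. Math. Phys.} 244, 2004.
\bibitem{GM1} A. Guionnet and \'E. Maurel-Segala. Combinatorial aspects of matrix models. \emph{ALEA} 1, 2006.
\bibitem{GM2} A. Guionnet and \'E. Maurel-Segala. Matrix models at low temperature. arXiv:2210.05239.
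\bibitem{GS} A. Guionnet and D. Shlyakhtenko. Free diffusions and matrix models with strictly convex interaction. \emph{Geom. Funct. Anal.} 18, 2009.
\bibitem{Je} D. Jekel. An elementary approach to free entropy theory for convex potentials. \emph{Anal. PDE} 13, 2020.
\bibitem{JNP} D. Jekel, E. A. Nikitopoulos and F. Parraud. Asymptotic expansion for transport maps between laws of multimatrix models. arXiv:2604.03213.
\bibitem{KZ} V. Kazakov and Z. Zheng. Analytic and numerical bootstrap for one-matrix model and ``unsolvable'' two-matrix model. \emph{J. High Energy Phys.}, 2022.
\bibitem{KZJ} V. A. Kazakov and P. Zinn-Justin. Two-matrix model with $ABAB$ interaction. \emph{Nuclear Phys. B} 546, 1999.
\bibitem{Le} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.
\bibitem{Ma} \'E. Maurel-Segala. High order expansion of matrix models and enumeration of maps. arXiv:math/0608192.
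\bibitem{PS} F. Parraud and K. Schnelli. The free energy of matrix models. \emph{Probab. Theory Related Fields} 193, 2025. arXiv:2310.12948.
\bibitem{Sh} M. Shcherbina. Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime. \emph{J. Stat. Phys.} 151, 2013.
\bibitem{tH} G. 't Hooft. A planar diagram theory for strong interactions. \emph{Nuclear Phys. B} 72, 1974.
\end{thebibliography}

\end{document}
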